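\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ad}{ad}

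\begin{document}
\title{On the hyperk\"ahler geometry of Calogero-Moser spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the generalised Calogero-Moser space $X_{\bc}$ of an arbitrary symplectic reflection group $G \subset Sp(V)$ is hyperk\"ahler for every parameter $\bc$, singular or not. For real $\bc$, rotating the complex structure turns $X_{\bc}$ into a crepant partial resolution of $V/G$ with the same singularities. This extends Kronheimer's construction of the ALE spaces to all dimensions. The proof is a non-abelian Hodge correspondence, which identifies the finite dimensional representations of any symplectic reflection algebra with real parameters with certain semistable $G$-equivariant sheaves on $V$. We deduce that the blocks of a symplectic reflection algebra at $t=0$ are Koszul, and we determine exactly the parameters to which an irreducible finite dimensional representation can be deformed.
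\end{abstract}
\maketitle

\section{Introduction}

Let $V$ be a symplectic vector space of dimension $2n$ and $G \subset Sp(V)$ a finite group generated by symplectic reflections, for instance a complex reflection group acting on $\fh \oplus \fh^*$. The \textit{symplectic reflection algebras} $H_{t,\bc}$ of Etingof and Ginzburg \cite{EG} deform $S(V) \rtimes G$. The spectrum $X_{\bc}$ of the centre of $H_{0,\bc}$, the \textit{generalised Calogero-Moser space}, deforms $V/G$. For $n=1$ these varieties are Kronheimer's ALE spaces \cite{Kr,CH}, and for wreath products they are quiver varieties \cite{Na,Wi,EG}. In both cases $X_{\bc}$ is a hyperk\"ahler quotient, and a change of complex structure turns the deformation of $V/G$ into a resolution.

No such quotient construction is known for general $G$, and $X_{\bc}$ is usually singular for every $\bc$. Bellamy \cite{Be}, extending work of Gordon \cite{Go}, proved this for all irreducible complex reflection groups except $G(m,1,n)$ and $G_4$. What remained of Kronheimer's picture was the theorem of Ginzburg and Kaledin \cite{GK} and Namikawa \cite{Nam} that $V/G$ has a projective symplectic resolution if and only if some $X_{\bc}$ is smooth. We show that the metric and the rotation exist for every group. Call $(t,\bc)$ \textit{real} if $t \in \R$ and $\bc(s^{-1}) = \overline{\bc(s)}$ for all reflections $s$.

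\begin{thm}\label{thm:intro}
For every $G$ and $\bc$, each symplectic leaf of $X_{\bc}$ is a hyperk\"ahler manifold. On the smooth locus the holomorphic symplectic form is a constant multiple of the usual one, and bounded subsets are relatively compact in $X_{\bc}$. In particular the metric is complete when $X_{\bc}$ is smooth.

If $\bc$ is real then, in another of its complex structures, the smooth locus of $X_{\bc}$ is the smooth locus of a projective crepant partial resolution $Y \rightarrow V/G$. This identification extends to a homeomorphism $X_{\bc} \rightarrow Y$, and corresponding points have isomorphic analytic germs.
\end{thm}

When $V/G$ has a crepant resolution, Joyce \cite{Jo} obtains hyperk\"ahler metrics on it by solving a Monge-Amp\`ere equation. Bielawski and Foscolo \cite{BF} use twistor theory to obtain metrics, not known to be complete, on open subsets of deformations of hyperk\"ahler cones. For dihedral groups, the agreement between the singularities of $X_{\bc}$ and those of a partial resolution was found by calculation in \cite{BBFJLS}. Our metrics are global and come from a finite system of quadratic matrix equations.

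The same equations apply to all finite dimensional representations, for any value of $t$. Let $z_1$ and $z_2$ be the central elements of $\C G$ given in (\ref{eq:z}) below. They are respectively linear and quadratic in $(t,\bc)$.

\begin{thm}\label{thm:hodge}
Let $(t,\bc)$ be real. The category of finite dimensional $H_{t,\bc}$-modules is equivalent to the category of finite dimensional $S(V) \rtimes G$-modules $M$ such that
\[
\tr_M(z_1) = \tr_M(z_2) = 0 \qquad \text{and} \qquad \tr_N(z_1) \ge 0 \ \text{ for all submodules } N \subset M.
\]
\end{thm}

Gordon and Martino \cite{GM} raised the problem of understanding the singularities of $X_{\bc}$. The next result gives a local model at every point, both for $X_{\bc}$ and for the algebra above it.

\begin{thm}\label{thm:koszul}
Let $(t,\bc)$ be arbitrary and $M$ a semisimple finite dimensional $H_{t,\bc}$-module. Then $\RHom(M,M)$ is a formal differential graded algebra and $\Ext^*(M,M)$ satisfies the hard Lefschetz theorem. The completion of $H_{0,\bc}$ at any point of $X_{\bc}$ is Morita equivalent to the completion of a Koszul algebra.
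\end{thm}

The closest results we know are Kaledin's Koszulity theorem for tilting bundles on conical symplectic resolutions \cite[\S 5.5]{BM}, and the work on his conjecture that symplectic singularities are conical, for which see \cite{XZ}. Finally, we describe how representations move with the parameter. For wreath products this was studied by Etingof and Montarani \cite{EM}.

\begin{cor}\label{cor:linear}
Let $M$ be a finite dimensional $G$-module which extends to an irreducible $H_{t,\bc}$-module for one value of $(t,\bc)$. Then the set of all parameters for which $M$ extends to a module is the linear space $\fp_M$ defined in (\ref{eq:pM}) by the character of $M$. For generic points of $\fp_M$ there is an irreducible extension.
\end{cor}

To prove these results we put a Hermitian metric on a module using King's theorem \cite{Ki}, as Sardo-Infirri \cite{SI} did for $S(V) \rtimes G$. This solves one matrix equation, whereas a rotation of the complex structure requires $\binom{2n}{2}$ of them. The main point (Proposition \ref{prop:main}) is that the one equation implies all the others. The mechanism is modelled on Verbitsky's theorem \cite{Ve} that a stable bundle with $SU(2)$-invariant Chern classes on a compact hyperk\"ahler manifold is hyperholomorphic, and on Simpson's correspondence \cite{Si}. Formality and the quadratic local models then follow by the methods of \cite{DGMS} and \cite{GoMi}.

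\section{The symplectic reflection algebra}

\subsection{Definitions and notation}\label{sec:defns}

Let $\omega \in \bigwedge^2 V^*$ be the symplectic form and $\mathcal{S}$ the set of $s \in G$ for which $1-s$ has rank two. Write $\omega_s$ for the form that agrees with $\omega$ on $\im(1-s)$ and has radical $\Ker(1-s)$. We regard the parameter $(t,\bc)$, where $\bc$ is a conjugation invariant function on $\mathcal{S}$, as the element
\[
\kappa = t\,\omega \otimes 1 + \sum_{s \in \mathcal{S}} \bc(s)\, \omega_s \otimes s \ \in\ {\textstyle\bigwedge^2} V^* \otimes \C G.
\]
Let $\fp$ be the space of these elements and $\fc$ the subspace $t=0$. The conjugate $\bar{\kappa}$ is obtained by conjugating $t$ and $\bc(s)$ and replacing $s$ by $s^{-1}$. A subscript $\R$ denotes the real points.

The algebra $H_\kappa = H_{t,\bc}$ is $T(V) \rtimes G$ modulo the relations $[x,y] = \kappa(x,y)$. Its associated graded algebra is $H_0 = S(V) \rtimes G$. We use the following facts about $t=0$, from \cite[\S\S 1 and 3]{EG}, \cite[\S 7]{BG} and \cite[\S 7]{Go}.
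\begin{itemize}
\item $H_{0,\bc}$ is a finite module over its centre $Z_{\bc}$, and $\mathrm{gr}\, Z_{\bc} = S(V)^G$.
\item $X_{\bc}$ is a normal irreducible Poisson variety with finitely many symplectic leaves. They are the components of the strata obtained by repeatedly taking singular loci.
\item Let $e \in \C G$ be the trivial idempotent. Over the smooth locus, $H_{0,\bc}e$ is a vector bundle. Its fibres are precisely the irreducible modules of dimension $|G|$, and each is isomorphic to $\C G$ as a $G$-module.
\end{itemize}

The group $G$ lies in a maximal compact subgroup of $Sp(V)$. So $V^*$ has a $G$-invariant Hermitian product with an orthonormal basis $\xi_1,\eta_1,\dots,\xi_n,\eta_n$ such that $\omega = \sum \xi_i \wedge \eta_i$. Let $j$ be the antilinear algebra automorphism of $\bigwedge V^*$ with $j\xi_i = \eta_i$ and $j\eta_i = -\xi_i$. It commutes with $G$. Let $\Lambda$ be the adjoint of $L = \omega \wedge -$. For a unit vector $\xi \in (1-s)V^*$ we have $\omega_s = \xi \wedge j\xi$. Hence $j\omega_s = \omega_s$ and $\Lambda \omega_s = 1$.

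For a finite dimensional unitary $G$-module $M$, consider the graded algebra
\[
\cE_M = \big({\textstyle\bigwedge} V^* \otimes \End M\big)^G .
\]
We give it the Hermitian product induced by that of $V^*$ and the Hilbert-Schmidt product. Brackets in $\cE_M$ are graded commutators, and they are killed by $\tr : \cE_M \rightarrow \bigwedge V^*$. Every $\kappa \in \fp$ defines an element of $\cE^2_M$. Put $(\alpha \otimes f)^\dagger = j\alpha \otimes f^*$. Then
\begin{equation}\label{eq:dagger}
(ab)^\dagger = (-1)^{|a||b|} b^\dagger a^\dagger, \qquad a^{\dagger\dagger} = (-1)^{|a|}a, \qquad \kappa^\dagger = \bar{\kappa}.
\end{equation}
An element $A = \sum (\xi_i \otimes X_i + \eta_i \otimes Y_i)$ of $\cE^1_M$ is an equivariant map $V \rightarrow \End M$, that is, a $T(V) \rtimes G$-module structure on $M$. We have $A^2(x,y) = [A(x),A(y)]$, so $A$ defines an $H_\kappa$-module if and only if $A^2 = \kappa$. Moreover
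\begin{equation}\label{eq:moment}
\Lambda(A^2) = \sum_i [X_i,Y_i], \qquad \Lambda [A,A^\dagger] = \sum_i \big([X_i,X_i^*] + [Y_i,Y_i^*]\big).
\end{equation}

\subsection{General results}

\begin{lem}\label{lem:central}
Every $\kappa \in \fp$ is central in $\cE_M$. If $A^2 = \kappa$ then $d = [A,-]$ is a differential, and $(\cE_M,d)$ is quasi-isomorphic to the differential graded algebra $\RHom_{H_\kappa}(M,M)$.
\end{lem}

\begin{proof}
For $\alpha \in \bigwedge V^*$, the element $s\alpha - \alpha$ lies in the ideal generated by the plane $(1-s)V^*$. Thus $\omega_s \wedge s\alpha = \omega_s \wedge \alpha$. If $a = \sum \alpha_i \otimes f_i$ is invariant, then $a = \sum s\alpha_i \otimes sf_is^{-1}$ and
\[
a\,(\omega_s \otimes s) = \sum (\omega_s \wedge s\alpha_i) \otimes sf_i = (\omega_s \otimes s)\,a.
\]
So $\kappa$ is central, and $d^2 = [\kappa,-] = 0$.

Let $P = H_\kappa \otimes_{\C G} (\bigwedge V \otimes M)$. The algebra $\cE_M$ acts on $P$, with $V^*$ acting by contraction. For dual bases $x_k$ of $V$ and $\phi_k$ of $V^*$, set $\partial_0(h \otimes w) = \sum hx_k \otimes \phi_k w$. This operator commutes with $\cE_M$ in the graded sense. Contraction with $\omega_s$ lands in $\bigwedge V^s$, where $s$ acts trivially, so the defining relations give $\partial_0^2 = -\kappa$. Therefore $\partial = A - \partial_0$ is a differential. The associated graded complex of $(P,\partial)$ is the Koszul complex of $S(V)$ tensored with $M$, so $P$ is a finite projective resolution of $M$. The map $\cE_M \rightarrow \End_{H_\kappa}(P)$ respects products and differentials. Its composite with the quasi-isomorphism $\End_{H_\kappa}(P) \rightarrow \Hom_{H_\kappa}(P,M)$ is bijective, which proves the lemma.
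\end{proof}

Define a symmetric bilinear form on $\cE_M^2$ by $q_M(a,b) = \frac{1}{2}\Lambda^2 \tr(ab)$.

\begin{lem}\label{lem:HR}
For $a \in \cE^2_M$ we have $q_M(a,a^\dagger) = \|\Lambda a\|^2 - \|a\|^2$.
\end{lem}

\begin{proof}
It suffices to show that
\begin{equation}\label{eq:HR}
\tfrac{1}{2}\Lambda^2(\alpha \wedge j\beta) = \Lambda\alpha \cdot \overline{\Lambda\beta} - \langle \alpha,\beta \rangle
\end{equation}
for monomials $\alpha,\beta \in \bigwedge^2 V^*$. The left hand side is the inner product of $\alpha \wedge j\beta$ with $\sum_{i<k} \xi_i \wedge \eta_i \wedge \xi_k \wedge \eta_k$. Both sides are $1$ if $\alpha = \xi_i \wedge \eta_i$ and $\beta = \xi_k \wedge \eta_k$ with $i \ne k$. Both are $-1$ if $\alpha = \beta$ involves two different indices. For all other pairs of basis monomials both vanish.
\end{proof}

For $\kappa \in \fp$, formula (\ref{eq:HR}) gives the elements used in Theorem \ref{thm:hodge}:
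\begin{equation}\label{eq:z}
\begin{split}
z_1 &= \Lambda\kappa = nt + \sum_s \bc(s)s, \\
z_2 &= \tfrac{1}{2}\Lambda^2(\kappa^2) = n(n-1)t^2 + 2(n-1)t\sum_s \bc(s)s + \sum_{s,s'} \bc(s)\bc(s')\big(1 - \langle \omega_s,\omega_{s'} \rangle\big)ss'.
\end{split}
\end{equation}
Thus $q_M(\kappa,\kappa) = \tr_M(z_2)$. We write $\kappa(M) = \tr_M(z_1)$ and define
\begin{equation}\label{eq:pM}
\fp_M = \{ \kappa \in \fp \ : \ \kappa(M) = 0 \text{ and } q_M(\kappa,\kappa') = 0 \text{ for all } \kappa' \in \fp \}.
\end{equation}
This subspace is stable under conjugation.

\begin{lem}\label{lem:pM}
If $M$ is an $H_\kappa$-module then $\kappa \in \fp_M$. Also, $\fc \subset \fp_{\C G}$.
\end{lem}

\begin{proof}
If $A^2 = \kappa$ then $2\kappa = [A,A]$ and $2\kappa\kappa' = [A,A\kappa']$ have trace zero. The second claim holds because the character of $\C G$ vanishes away from $1$, and $\omega_s \wedge \omega_{s^{-1}} = \omega_s^2 = 0$.
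\end{proof}

Let $\theta \in \fp_\R$. A module $M$ is \textit{$\theta$-semistable} if $\theta(M) = 0$ and $\theta(N) \ge 0$ for all submodules $N$. It is \textit{stable} if it is non-zero and the inequality is strict for $N \neq 0,M$. It is \textit{polystable} if it is a direct sum of stable modules. For $\theta = 0$, stable means irreducible. We will need the following form of the Kempf-Ness theorem, which is \cite[\S\S 3--6]{Ki} applied to the McKay quiver.

\begin{thm}[King]\label{thm:king}
A point of $\cE^1_M$ is $\theta$-polystable if and only if its $GL(M)^G$-orbit contains a solution of
\begin{equation}\label{eq:king}
\Lambda[A,A^\dagger] = 2\Lambda\theta.
\end{equation}
The solutions in the orbit then form a single $U(M)^G$-orbit. The space of solutions modulo $U(M)^G$ is homeomorphic to the geometric invariant theory quotient, which is projective over the affine quotient.
\end{thm}

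King takes integral stability parameters; for real ones see \cite{AG}. In that case the algebraic quotient is formed with any integral parameter having the same signs as $\theta$ on the $G$-submodules of $M$. The continuous bijection is still a homeomorphism, because both spaces are proper over the affine quotient.

For $\zeta = (\theta,\kappa) \in \fp_\R \oplus \fp$, let $\cN_\zeta(M)$ be the reduced subvariety of this quotient defined by $A^2 = \kappa$. Its points are the $\theta$-polystable $H_\kappa$-modules isomorphic to $M$ over $G$. In general it has several components.

\begin{defn}
For $\zeta \in \fc_\R \oplus \fc$, let $Y_\zeta$ be the closure of the stable locus in $\cN_\zeta(\C G)$.
\end{defn}

\begin{lem}[compare {\cite[Theorem 3.7]{EG}}]\label{lem:CM}
There is an isomorphism $Y_{(0,\bc)} \cong X_{\bc}$ taking the stable locus to the smooth locus.
\end{lem}

\begin{proof}
The bundle $H_{0,\bc}e$ gives a morphism from the smooth locus of $X_{\bc}$ onto the stable locus. So $Y_{(0,\bc)}$ is irreducible and taking central characters defines a birational morphism $Y_{(0,\bc)} \rightarrow X_{\bc}$. The coordinate ring of $Y_{(0,\bc)}$ is generated by traces of elements of $H_{0,\bc}$, by \cite{LP}. These elements are integral over $Z_{\bc}$, hence so are their traces. The morphism is therefore finite, and it is an isomorphism since $X_{\bc}$ is normal.
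\end{proof}

\section{Hyperk\"ahler generalised Calogero-Moser spaces}\label{sec:main}

\subsection{The main result}

Multiplication by $i$ and the map $\dagger$ make $\cE^1_M$ a quaternionic Hermitian vector space. A unit quaternion $u = (a,b)$, with $|a|^2 + |b|^2 = 1$, acts by the isometry $uA = aA + bA^\dagger$. We let it act on $\zeta = (\theta,\kappa)$ by
\begin{equation}\label{eq:rot}
u\zeta = \big( (|a|^2 - |b|^2)\theta - a\bar{b}\kappa - \bar{a}b\bar{\kappa},\ \ a^2\kappa + 2ab\,\theta - b^2\bar{\kappa} \big).
\end{equation}
If $\zeta$ is viewed as the triple $(\theta, \mathrm{Re}\,\kappa, \mathrm{Im}\,\kappa) \in \R^3 \otimes \fp_\R$, this is the usual action through $SO(3)$. For real $\kappa$, the choice $a = -b = 1/\sqrt{2}$ takes $(0,\kappa)$ to $(\kappa,0)$.

\begin{thm}\label{thm:main}
Let $\zeta = (\theta,\bc) \in \fc_\R \oplus \fc$.
\begin{enumerate}
\item The variety $Y_\zeta$ is normal and its smooth locus is its stable locus. There is a projective, birational, crepant morphism $Y_\zeta \rightarrow X_{\bc}$.
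\item The smooth locus is hyperk\"ahler, and its holomorphic symplectic form is a constant multiple of the pull back of the form on $X_{\bc}$. Its bounded subsets are relatively compact in $Y_\zeta$. The other strata obtained by repeatedly taking singular loci are also hyperk\"ahler.
\item Each unit quaternion $u$ defines a homeomorphism $Y_\zeta \rightarrow Y_{u\zeta}$ under which corresponding points have isomorphic analytic germs. On the smooth loci these maps are isometries, and they realise all the complex structures of the hyperk\"ahler structure.
\end{enumerate}
\end{thm}

By Lemma \ref{lem:CM} this implies Theorem \ref{thm:intro}, with $Y = Y_{(\bc,0)}$. The proof rests on the following identity.

\begin{prop}\label{prop:main}
Let $A \in \cE^1_M$ satisfy $A^2 = \kappa$ and $\Lambda[A,A^\dagger] = 2\Lambda\theta$, where $\kappa \in \fp$ and $\theta \in \fp_\R$. Then
\[
\big\| [A,A^\dagger] - 2\theta \big\|^2 = -4\, q_M(\theta,\theta).
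\]
\end{prop}

\begin{proof}
Let $\Phi = [A,A^\dagger] = dA^\dagger$. By Lemma \ref{lem:central}, $d\Phi = 0$ and $d\theta = 0$. Hence $\Phi^2 = [A,A^\dagger\Phi]$ and $\Phi\theta = [A,A^\dagger\theta]$ have trace zero, and
\[
q_M(\Phi - 2\theta, \Phi - 2\theta) = 4\,q_M(\theta,\theta).
\]
The element $\Phi - 2\theta$ is fixed by $\dagger$, by (\ref{eq:dagger}), and it is killed by $\Lambda$. By Lemma \ref{lem:HR} the left hand side equals $-\|\Phi - 2\theta\|^2$.
\end{proof}

\subsection{Harmonic modules}

\begin{defn}
Let $\zeta = (\theta,\kappa) \in \fp_\R \oplus \fp$. We say that $A \in \cE^1_M$ is \textit{$\zeta$-harmonic} if
\[
A^2 = \kappa \qquad \text{and} \qquad [A,A^\dagger] = 2\theta.
\]
\end{defn}

\begin{lem}\label{lem:harm}
\begin{enumerate}
\item A $\theta$-polystable $H_\kappa$-module $M$ satisfies $q_M(\theta,\theta) \le 0$. Equality holds if and only if $M$ is isomorphic to a $\zeta$-harmonic module.
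\item If $A$ is $\zeta$-harmonic then $uA$ is $u\zeta$-harmonic.
\item If $\theta,\kappa \in \fp_M$ then $A \mapsto uA$ induces a homeomorphism $\cN_\zeta(M) \rightarrow \cN_{u\zeta}(M)$ matching the stable loci.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is Theorem \ref{thm:king} together with Proposition \ref{prop:main}. For (2), note that $(A^\dagger)^2 = -\bar{\kappa}$ and $(uA)^\dagger = \bar{a}A^\dagger - \bar{b}A$. Expanding $(uA)^2$ and $[uA,(uA)^\dagger]$ gives (\ref{eq:rot}).

In (3), the components of $u\zeta$ also lie in $\fp_M$. So both varieties are spaces of harmonic elements modulo $U(M)^G$, and $u$ commutes with this group. A solution of (\ref{eq:king}) is stable exactly when its stabiliser in $U(M)^G$ consists of scalars, a condition preserved by $u$.
\end{proof}

In particular, taking $\theta = 0$, every semisimple finite dimensional $H_\kappa$-module is harmonic for some Hermitian metric.

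\begin{lem}\label{lem:formal}
Let $A$ be harmonic. The differential graded algebras $(\cE_M,[uA,-])$ are formal, and their cohomology algebras are isomorphic for all $u$. On cohomology, $L^k$ is an isomorphism from degree $n-k$ to degree $n+k$.
\end{lem}

\begin{proof}
Let $d = [A,-]$ and $d' = [A^\dagger,-]$. Since $\kappa$, $\bar{\kappa}$ and $\theta$ are central,
\[
d^2 = (d')^2 = [d,d'] = 0.
\]
Write $\varepsilon(\phi)$ for exterior multiplication by $\phi \in V^*$. A check on the basis gives $[\Lambda,\varepsilon(\phi)] = \varepsilon(j\phi)^*$. If $A = \sum \phi_k \otimes A_k$ then $d = \sum \varepsilon(\phi_k) \otimes \ad A_k$ and $d' = \sum \varepsilon(j\phi_k) \otimes \ad A_k^*$. We obtain the K\"ahler identities
\[
[\Lambda,d] = (d')^*, \qquad [\Lambda,d'] = -d^*.
\]
They imply that $[d,(d')^*] = [d',d^*] = 0$. Applying $[\Lambda,-]$ to $[d,d'] = 0$ shows that $d$ and $d'$ have the same Laplacian $\Delta$. Let $\cH = \Ker \Delta$. On every other eigenspace of $\Delta$, the operators $d$, $d'$ and their adjoints generate a non-degenerate Clifford algebra. Hence $\cE_M$ is the direct sum of $\cH$, where $d = d' = 0$, and a free module over the exterior algebra on $d$ and $d'$.

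It follows that for $a \neq 0$ the algebra maps
\begin{equation}\label{eq:zigzag}
(\cE_M,\ ad + bd') \longleftarrow (\Ker d',\ ad) \longrightarrow (H^*(\cE_M,d'),\ 0)
\end{equation}
are quasi-isomorphisms. If $a = 0$ the cohomology is again $H^*(\cE_M,d')$, and formality follows by applying the above to the harmonic element $uA$. Finally $[L,d] = 0$ and $[L,d^*] = -d'$, so $L$ commutes with $\Delta$. Thus $\cH$ inherits the Lefschetz isomorphisms of $\bigwedge V^*$.
\end{proof}

\begin{lem}\label{lem:local}
Let $A$ be $\zeta$-harmonic. The analytic germ of $\cN_\zeta(M)$ at $A$ is isomorphic to the germ at $0$ of the reduced cone
\[
\{ h \in \Ext^1(M,M) \ : \ h^2 = 0 \} /\!/ \Aut(M).
\]
Stable points correspond to closed orbits with scalar stabiliser. In particular, the germs of $\cN_\zeta(M)$ at $A$ and of $\cN_{u\zeta}(M)$ at $uA$ are isomorphic, compatibly with the stable loci.
\end{lem}

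\begin{proof}
The reductive group $\Aut(M)$ is the group of units of $\cH^0$. It commutes with $d$, $d'$ and $\Lambda$, and hence with $d^*$. By Luna's slice theorem the germ is that of $\Sigma /\!/ \Aut(M)$, with the same stabilisers, where
\[
\Sigma = \{ x \in \cE^1_M \ : \ d^*x = 0, \ dx + x^2 = 0 \}.
\]
Let $\delta$ be the operator equal to $0$ on $\cH$ and to $d^*\Delta^{-1}$ on its orthogonal complement. For small $h \in \cH^1$ let $x(h)$ be the small fixed point of the contraction $x \mapsto h - \delta(x^2)$. By Kuranishi's theorem \cite{GoMi}, the equivariant map $h \mapsto x(h)$ identifies $\Sigma$, near $0$, with the set of $h$ for which $x(h)^2$ has zero projection to $\cH$.

Now $\Ker d' = \cH \oplus \im d'$ is a subalgebra in which $\im d'$ is an ideal. Also $\delta(\Ker d') \subset \im d'$, because $d^*$ anticommutes with $d'$. So the contraction preserves $h + \im d'$. Therefore $x(h) \in h + \im d'$ and $x(h)^2 \in h^2 + \im d'$. The equation on $h$ thus says that $h^2$ vanishes in cohomology.

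The resulting cone depends only on the graded algebra $\Ext^*(M,M)$, so the last statement follows from Lemma \ref{lem:formal}.
\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}

Take $M = \C G$. By Lemmas \ref{lem:pM}, \ref{lem:harm} and \ref{lem:local}, each $u$ gives a homeomorphism $Y_\zeta \rightarrow Y_{u\zeta}$ that matches the stable loci and the isomorphism types of germs.

\subsection*{Claim 1} For a dense set of $u$ we have $Y_{u\zeta} = X_{\bc'}$, where $u\zeta = (\theta',\bc')$.

\medskip\noindent
For a $G$-submodule $N \subset M$,
\[
\bc'(N) = a^2\,\bc(N) + 2ab\,\theta(N) - b^2\,\overline{\bc(N)}.
\]
There are finitely many $N$ up to isomorphism. So, after excluding finitely many ratios $[a:b]$, the equation $\bc'(N) = 0$ forces $\bc(N) = \theta(N) = 0$, and hence $\theta'(N) = 0$. By Lemma \ref{lem:pM} this applies to every submodule of an $H_{0,\bc'}$-module structure on $M$. Thus $\theta'$-stability is the same as $0$-stability, and Lemma \ref{lem:CM} proves the claim.

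We call such $u$ \textit{general}. Comparing germs with those of $X_{\bc'}$ shows that $Y_\zeta$ is normal, and that its smooth locus is connected and equal to its stable locus.

\subsection*{Claim 2} The strata of $Y_\zeta$ are hyperk\"ahler.

\medskip\noindent
Up to constants, the maps (\ref{eq:moment}) form the hyperk\"ahler moment map for $U(M)^G$ acting on the flat space $\cE^1_M$. Let
\[
Q_\zeta = \{ A \ : \ \Lambda(A^2) = \Lambda\bc, \ \Lambda[A,A^\dagger] = 2\Lambda\theta \} / U(M)^G .
\]
Its stable locus is a hyperk\"ahler manifold \cite{HKLR}. The complex structures are obtained from the identifications $u : Q_\zeta \rightarrow Q_{u\zeta}$ and Theorem \ref{thm:king}. For general $u$, the stable locus of $Y_{u\zeta}$ is a smooth closed subvariety of the stable locus of $Q_{u\zeta}$. So the stable locus of $Y_\zeta$ is a submanifold whose tangent spaces are preserved by a dense set of the complex structures, and therefore by all of them. The three K\"ahler forms restrict to closed forms on it, so the induced metric is hyperk\"ahler. The function $\|A\|$ is proper on $Y_\zeta$ and $1$-Lipschitz for this metric. Hence bounded subsets are relatively compact.

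The lower strata are treated in the same way. They are determined by the isomorphism types of germs, so they do not depend on $u$. For general $u$ their components are the leaves of $X_{\bc'}$. The orbit type strata of $Q_\zeta$ are hyperk\"ahler manifolds, and smooth subvarieties in every complex structure \cite{DS,Ma}. It is therefore enough to see that the orbit type is constant along a leaf.

For $z \in Z_{\bc'}$, choose a lift $\tilde{z} \in H_{t,\bc'}$ commuting with $G$, where $t$ is an indeterminate. Then $t^{-1}[\tilde{z},-]$ reduces modulo $t$ to a derivation of $H_{0,\bc'}$ that kills $\C G$. It defines a $GL(M)^G$-invariant vector field on the variety of module structures, lifting the Hamiltonian vector field of $z$. The flow of an invariant vector field preserves the fixed locus of every subgroup. So Hamiltonian flows preserve orbit types, which proves the claim.

\subsection*{Claim 3} On the smooth locus of $X_{\bc}$, the holomorphic symplectic form $\sigma$ of Claim 2 is a constant multiple of the form defined by the Poisson bracket.

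\medskip\noindent
The form $\sigma$ is induced by the form $\Lambda \tr(xy)$ on $\cE^1_M$, so it is algebraic and independent of $\theta$. When $\bc = 0$, the irreducible module at a free orbit in $V^*$ is the ring of functions on that orbit. The operators $A(x)$ are diagonal, and $\sigma$ is $|G|$ times the standard form on $V^*$.

The smooth loci of the $X_{z\bc}$, for $z \in \C$, form a smooth irreducible family. It carries an action of $\C^*$ in which $V$ has weight one and $z$ has weight two. Our two forms are relative $2$-forms of weight two, and some non-trivial linear combination of them vanishes at $z = 0$. Suppose that this combination is non-zero. Dividing by the largest possible power of $z$ then gives a non-zero $2$-form of weight at most $0$ on the smooth locus of $V^*/G$. Its pull back extends to $V^*$, since the non-free locus has codimension at least two. But non-zero $2$-forms on $V^*$ have weight at least two. This contradiction proves the claim.

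\medskip
It remains to prove the last part of (1). The projective morphism $\cN_\zeta(M) \rightarrow \cN_{(0,\bc)}(M)$ is an isomorphism over the irreducible modules. These form a non-empty open subset of the stable locus of $Y_\zeta$, which is smooth and connected. So the morphism restricts to a projective birational morphism $Y_\zeta \rightarrow X_{\bc}$. By Claim 3 the symplectic form pulls back to a non-degenerate form on the whole smooth locus of $Y_\zeta$, so the morphism is crepant. \qed

\medskip
For $\theta = 0$ the metric is a K\"ahler quotient at level zero, so $\|A\|^2$ is a K\"ahler potential. Explicitly, let $x_k$ be an orthonormal basis of $V$. The potential takes an irreducible module to the minimum of $\sum_k \tr(x_kx_k^*)$ over all $G$-invariant Hermitian metrics on that module.

\section{Finite dimensional representations}

\subsection{The correspondence}

For $\zeta = (\theta,\kappa) \in \fp_\R \oplus \fp$, let $\cC_\zeta$ be the category of finite dimensional $\theta$-semistable $H_\kappa$-modules $M$ with $q_M(\theta,\theta) = 0$. The category $\cC_{(0,\kappa)}$ contains all finite dimensional $H_\kappa$-modules. Hence Theorem \ref{thm:hodge} is the case $\zeta = (0,\kappa)$, $u\zeta = (\kappa,0)$ of the following.

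\begin{thm}
For every unit quaternion $u$, the categories $\cC_\zeta$ and $\cC_{u\zeta}$ are equivalent.
\end{thm}

\begin{proof}
A semistable module is an iterated extension of stable ones. The number $q_M(\theta,\theta)$ is additive in $M$, and it is non-positive on stable modules by Lemma \ref{lem:harm}. Thus $\cC_\zeta$ consists of the iterated extensions of $\zeta$-harmonic modules.

The $\zeta$-harmonic modules form a differential graded category, whose morphism complexes are the blocks of the algebras $\cE_{M \oplus M'}$. By Lemma \ref{lem:central} its triangulated hull is the subcategory that they generate in the derived category of $H_\kappa$. The map $A \mapsto uA$ is a bijection between $\zeta$-harmonic and $u\zeta$-harmonic modules. The maps (\ref{eq:zigzag}) respect blocks, so the two differential graded categories are quasi-equivalent. We obtain an equivalence of triangulated hulls matching the harmonic modules, and it restricts to their iterated extensions.
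\end{proof}

\subsection{Koszulity}

\begin{proof}[Proof of Theorem \ref{thm:koszul}]
Semisimple modules are harmonic, so the first assertion follows from Lemmas \ref{lem:central} and \ref{lem:formal}.

Now let $H = H_{0,\bc}$ and let $\mathfrak{m}$ be a maximal ideal of $Z_{\bc}$. Let $M$ be the direct sum of the irreducible modules killed by $\mathfrak{m}$, each taken once, and put $E = \Ext_H^*(M,M)$. The module $M$ is a compact object of the derived category. By formality and \cite{Ke}, the functor $\RHom_H(M,-)$ identifies the localising subcategory generated by $M$ with the derived category of differential graded $E$-modules.

Let $I$ be the injective hull of $M$. By the Artin-Rees lemma, each element of $I$ is killed by a power of $\mathfrak{m}$, so $I$ lies in this subcategory. Its image has cohomology $\Hom_H(M,I) = E^0$, in degree zero. Since $E^0$ is semisimple and $E$ is non-negatively graded, there is no room for higher operations, and the image is quasi-isomorphic to $E/E^{>0}$. The bar resolution now gives
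\[
\Ext^m_H(I,I) \cong \prod_{i \ge 0} \big( \Tor^E_i(E^0,E^0)_{i-m} \big)^*,
\]
where the last subscript is the internal degree. The left hand side vanishes for $m \neq 0$. So $\Tor_i^E(E^0,E^0)$ is concentrated in degree $i$, that is, $E$ is Koszul. The case $m=0$ identifies $\End_H(I)$ with the completion of the Koszul dual of $E$, which is again Koszul. By Matlis duality, $\End_H(I)$ is, up to passing to the opposite ring, the basic algebra of the $\mathfrak{m}$-adic completion of $H$.
\end{proof}

\subsection{Changing the parameter}

Fix a $G$-module $M$ and a subspace $\fl \subset \fp_M$ stable under conjugation. Call $\kappa \in \fl$ \textit{generic} if, for all $G$-submodules $N \subset M$, the condition $\kappa \in \fp_N$ implies $\fl \subset \fp_N$. This excludes finitely many proper subspaces of $\fl$. Write $\zeta \sim \zeta'$ if there is a homeomorphism $\cN_\zeta(M) \rightarrow \cN_{\zeta'}(M)$ that matches the stable loci and the isomorphism types of germs, as in Lemma \ref{lem:local}. We change one component of $\zeta$ at a time, a device familiar from the theory of quiver varieties.

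\begin{lem}\label{lem:move}
Let $\theta \in \fl_\R$ and $\kappa \in \fl$. If $\kappa$ is generic then $(\theta,\kappa) \sim (0,\kappa)$. If $\theta$ is generic then $(\theta,\kappa) \sim (\theta,0)$.
\end{lem}

\begin{proof}
Let $\kappa$ be generic and $N$ a submodule of an $H_\kappa$-module structure on $M$. Then $\kappa \in \fp_N$ by Lemma \ref{lem:pM}, so $\theta(N) = 0$. Hence $\cN_{(\theta,\kappa)}(M) = \cN_{(0,\kappa)}(M)$.

Now let $\theta$ be generic and write $(\theta,\kappa)$ as a real triple $(\theta,\alpha,\beta)$. The element $\theta + i\alpha$ is generic, because each $\fp_N$ is stable under conjugation. Cyclic permutations are rotations, so Lemmas \ref{lem:harm} and \ref{lem:local} and the first part give
\[
(\theta,\alpha,\beta) \sim (\beta,\theta,\alpha) \sim (0,\theta,\alpha) \sim (\alpha,0,\theta) \sim (0,0,\theta) \sim (\theta,0,0). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:linear}]
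By Lemma \ref{lem:pM}, only parameters in $\fp_M$ can occur. Suppose that $M$ is an irreducible $H_\kappa$-module. Take $\fl = \fp_M$ and a generic $\theta \in \fl_\R$. Then $M$ is $\theta$-stable. For every $\kappa' \in \fp_M$, Lemma \ref{lem:move} gives $(\theta,\kappa) \sim (\theta,\kappa')$, so $M$ carries a $\theta$-stable $H_{\kappa'}$-module structure. If $\kappa'$ is generic then $(\theta,\kappa') \sim (0,\kappa')$, and we obtain an irreducible one.
\end{proof}

\begin{cor}
Suppose that $\bc,\bc' \in \fc$ lie in the same subspaces $\fp_N$, as $N$ runs over the $G$-submodules of $\C G$. Then there is a homeomorphism $X_{\bc} \rightarrow X_{\bc'}$ under which corresponding points have isomorphic analytic germs.
\end{cor}

\begin{proof}
Take $M = \C G$ and let $\fl$ be the intersection of $\fc$ with those $\fp_N$ that contain $\bc$. Both $\bc$ and $\bc'$ are generic in $\fl$. For generic $\theta \in \fl_\R$ we get $(0,\bc) \sim (\theta,\bc) \sim (\theta,\bc') \sim (0,\bc')$.
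\end{proof}

\section{The exceptional group $G_4$}

Let $G = G_4$ act on $V = \fh \oplus \fh^*$. Bellamy \cite{Be} proved that $X_{\bc}$ is smooth for generic $\bc$ and deduced that $V/G$ has a symplectic resolution. Lehn and Sorger \cite{LS} then constructed resolutions by blowing up. Combining the smoothness with Theorem \ref{thm:main} gives the following.

\begin{cor}
For generic $\bc$, the space $X_{\bc}$ associated to $G_4$ is a complete hyperk\"ahler manifold of real dimension eight. For generic real $\bc$ it is isometric to the moduli space of $\bc$-stable $S(V) \rtimes G_4$-module structures on $\C G_4$, which is a symplectic resolution of $V/G_4$.
\end{cor}

We end by using this group to illustrate Theorem \ref{thm:hodge}. Its reflections form two classes $\{s_1,\dots,s_4\}$ and $\{s_1^{-1},\dots,s_4^{-1}\}$, on which $\bc$ takes values $c_1$ and $c_2$. For $i \neq k$ we have $\langle \omega_{s_i},\omega_{s_k} \rangle = 1/3$. Let $M = \C \oplus \fh$ be the quotient of $S(V)$ by $\fh^*$ and all elements of degree at least two. For a suitable primitive cube root of unity $w$, its character takes the values $1-w$, $-w$ and $1$ on $s_i$, $s_is_k$ and $s_is_k^{-1}$ respectively. Substituting into (\ref{eq:z}) gives
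\[
\kappa(M) = 6t + 4(1-w)c_1 + 4(1-\bar{w})c_2, \qquad q_M(\kappa,\kappa) = \tfrac{1}{6}\,\kappa(M)^2 .
\]
So $\fp_M$ is the plane $\kappa(M) = 0$. The only proper non-zero submodule of $M$ is $\fh$, and therefore $M$ is stable for every real $\kappa$ in this plane with $\kappa(\fh) > 0$. Rotating it produces a three dimensional irreducible representation of the rational Cherednik algebra $H_\kappa$. By Corollary \ref{cor:linear}, a representation with this $G_4$-structure exists exactly when $\kappa(M) = 0$.

\end{document}
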